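\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\Sph{{\mathbb S}^2}
\def\bA{{\mathbf A}}
\def\bB{{\mathbf B}}
\def\bD{{\mathbf D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}
\title{Uniqueness and stability results for the 't~Hooft--Polyakov monopole with arbitrary Higgs coupling}
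\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 't Hooft--Polyakov monopole of $SU(2)$ Yang--Mills--Higgs theory on $\RR^3$, for a class of potentials that includes the quartic one with every positive coupling constant. We prove that the radial equations have exactly one solution, even when sign changes are allowed. We then prove that the monopole is linearly stable and nondegenerate under arbitrary, non-symmetric perturbations. It follows that it is a strict local minimizer of the energy, and is orbitally stable, modulo translations and gauge transformations.
\end{abstract}

\section{Introduction}

This paper starts from the boundary value problem
\begin{align}
&h''+\frac2r h'-\frac{2K^2}{r^2}h=V'(h),\qquad K''+\frac{1-K^2}{r^2}K=h^2K\qquad\text{in }(0,\infty),\label{ODE}\\
&h(0)=0,\quad K(0)=1,\qquad h(\infty)=1,\quad K(\infty)=0.\label{BC}
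\end{align}
The boundary values are understood as limits, and $V\in C^\infty(\RR)$ is an even function with
\begin{equation}\label{condV}
\begin{cases}
V(1)=0,\quad V''(1)>0,\quad |V''(s)|\le C(1+s^4),\\
V'<0\ \text{ in }(0,1),\qquad V'\ge0\ \text{ in }[1,\infty).
\end{cases}
\end{equation}
The physical example is $V(s)=\frac\lambda4(1-s^2)^2$ with $\lambda>0$. The system \eqref{ODE} describes the critical points of
\begin{equation}\label{Irad}
I[h,K]=\int_0^\infty\Big[K'^2+\frac{(1-K^2)^2}{2r^2}+\frac{r^2}{2}h'^2+K^2h^2+r^2V(h)\Big]dr ,
\end{equation}
and its solutions are the profiles of the magnetic monopole found in 1974 by 't~Hooft \cite{tH} and Polyakov \cite{Po}.

Our aim is to show that this monopole is unique in its symmetry class and stable outside it. When $V\equiv0$, the monopole is explicit \cite{PS} and is stable because it attains Bogomolny's topological lower bound \cite{Bo}. For $\lambda>0$ no formula is known and the bound is not attained. Topology then prevents decay to the vacuum, but it does not prevent the energy from being lowered by breaking the symmetry.

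We begin with the profile.

\begin{theorem}\label{thm:unique}
Assume \eqref{condV}. Then \eqref{ODE}--\eqref{BC} has exactly one solution $(h,K)$ of class $C^2(0,\infty)$. It satisfies
\[
0<h<1,\qquad 0<K<1,\qquad h'>0,\qquad 0<-K'<hK\qquad\text{in }(0,\infty).
\]
\end{theorem}

No sign or energy condition is imposed, so there are no radially excited monopoles. The proof rests on the idea used by Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ1} for the scalar equation of the nematic hedgehog: a dilated solution is a strict super-solution, and one can slide in the variable $\log r$. For positive solutions, \eqref{ODE} is cooperative in $(h,-K)$, and the two terms that break scale invariance, $V'(h)$ and $h^2K$, both have the required sign. Sign changes are excluded by separate monotonicity formulas.

\subsection{The Yang--Mills--Higgs model and stability of the monopole}

We identify $\mathfrak{su}(2)$ with $(\RR^3,\times)$. A configuration is a quadruple $\bA=(A_1,A_2,A_3,A_4)$ of maps $\RR^3\to\RR^3$. Here $A=(A_1,A_2,A_3)$ is the gauge potential and $\Phi=A_4$ is the Higgs field. Latin indices run from $1$ to $3$, the indices $\mu,\nu$ run from $1$ to $4$, and $\partial_4=0$. Put
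\[
D_\mu=\partial_\mu+A_\mu\times,\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+A_\mu\times A_\nu ,
\]
so that $D_4=\Phi\times$ and $F_{i4}=D_i\Phi$. The energy is
\[
\cE[\bA]=\int_{\RR^3}\Big[\frac12\sum_{i<j}|F_{ij}|^2+\frac12\sum_i|D_i\Phi|^2+V(|\Phi|)\Big]dx .
\]
Two configurations are \emph{equivalent} if they differ by a translation and a gauge transformation in $H^2_{\rm loc}(\RR^3;SO(3))$. Equivalent configurations have the same energy.

From now on $\bA$ denotes the \emph{'t Hooft--Polyakov monopole}
\begin{equation}\label{monopole}
\Phi=h(r)\,n,\qquad A(e)=\frac{K(r)-1}{r}\,n\times e\quad(e\in\RR^3),\qquad r=|x|,\quad n=\frac xr ,
\end{equation}
where $A(e)=\sum e^iA_i$ and $(h,K)$ is given by Theorem \ref{thm:unique}. For this ansatz $\cE=4\pi I$, and the Euler--Lagrange equations of $\cE$ reduce to \eqref{ODE}. We write
\[
\bD\chi=(D_\mu\chi)_\mu,\qquad \bD^*u=-\sum_\mu D_\mu u_\mu .
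\]
The energy space $\cH$ of perturbations $u=(u_1,\dots,u_4)$ is the completion of $C_c^\infty$ for the norm
\[
\|u\|_\cH^2=\int_{\RR^3}\Big[\sum_{\mu,\nu}|D_\mu u_\nu|^2+|u_4|^2\Big]dx .
\]
It contains $H^1=H^1(\RR^3)$ as a dense subspace. The second variation and its gauge-fixed version are
\[
Q[u]=\frac{d^2}{ds^2}\Big|_{s=0}\cE[\bA+su],\qquad \widetilde Q[u]=Q[u]+\int_{\RR^3}|\bD^*u|^2\,dx .
\]
The symmetries give four zero modes of $\widetilde Q$. Three are the translation modes $T_j=(F_{j\mu})_\mu$. The fourth is $T_0=\bD(\gamma n)$, where
\begin{equation}\label{gamma}
(r^2\gamma')'=2K^2\gamma,\qquad\gamma(0)=0,\quad\gamma(\infty)=1 ;
\end{equation}
it generates the unbroken $U(1)$ gauge symmetry. Let $\cN={\rm span}\{T_0,T_1,T_2,T_3\}$. Our main result is the following.

\begin{theorem}\label{thm:linear}
Assume \eqref{condV}.

{\rm(i)} The form $\widetilde Q$ is non-negative on $\cH$ and vanishes exactly on $\cN$. On each closed subspace of $\cH$ that meets $\cN$ only at $0$, one has $\widetilde Q[u]\ge c\|u\|_\cH^2$ for some $c>0$.

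{\rm(ii)} The form $Q$ is non-negative on $\cH$. If $u\in H^1$ and $Q[u]=0$, then $u$ is the sum of a translation mode $\sum_{j=1}^3y_jT_j$ and an infinitesimal gauge transformation $\bD\chi$.
\end{theorem}

The photon is massless, so the norm of $\cH$ does not control the $L^2$ norm. Coercivity in $\cH$ is nevertheless enough for the nonlinear problem.

\begin{theorem}\label{thm:nonlinear}
Assume \eqref{condV}. There are $\delta,c>0$ with the following property. Let $\bB$ be joined to $\bA$ by a continuous path in $\bA+H^1$ along which $\cE\le\cE[\bA]+\delta$. Then $\bB$ is equivalent to $\bA+u$ for some $u\in H^1$ with
\[
\cE[\bB]-\cE[\bA]\ge c\,\|u\|_\cH^2 .
\]
In particular, if $v\in H^1$ and $\|v\|_\cH$ is small, then $\cE[\bA+v]\ge\cE[\bA]$, with equality only if $\bA+v$ is equivalent to $\bA$.
\end{theorem}

In the temporal gauge, the time-dependent Yang--Mills--Higgs equations have the conserved energy $\cE[\bB]+\frac12\|\partial_t\bB\|_{L^2}^2$. We obtain orbital stability.

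\begin{corollary}\label{cor:orbital}
Assume \eqref{condV}. Let $\bB$ be an energy-conserving solution of these equations with $\bB-\bA\in C([0,T);H^1)\cap C^1([0,T);L^2)$, where $T\le\infty$. If $\eps=\|\bB(0)-\bA\|_\cH+\|\partial_t\bB(0)\|_{L^2}\le\eps_0$, then for every $t\in[0,T)$ the configuration $\bB(t)$ is equivalent to some $\bA+u(t)$ with
\[
\|u(t)\|_\cH+\|\partial_t\bB(t)\|_{L^2}\le C\eps .
\]
The constants $\eps_0,C>0$ depend only on $V$.
\end{corollary}

\begin{remark}
These stability statements are local. We do not prove that $\bA$ minimizes $\cE$ in its whole topological class, nor that it is asymptotically stable.
\end{remark}

\subsection{Earlier work and plan of the paper}

For the quartic potential, a profile was constructed variationally by Tyupkin, Fateev and Shvarts \cite{TFS} and by shooting by McLeod and Wang \cite{MW}. Maison \cite{Ma} proved uniqueness for $\lambda=0$. For $\lambda>0$, Forg\'acs, Obadia and Reuillon \cite{FOR} computed the profile to high precision and reported numerical evidence for its monotonicity.

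The closest work on stability is that of Baacke \cite{Ba}. He derived the equations for spherical and non-spherical fluctuations and checked the Jacobi criterion numerically. Related numerical studies are \cite{RS}, for vanishing angular momentum, and \cite{GV}, for electroweak monopoles. To our knowledge, neither uniqueness nor stability had been proved for general $\lambda>0$.

More is known for abelian vortices in the plane. Uniqueness of the profile was proved for large coupling in \cite{ABG}, and recently for all couplings by Murakami \cite{Mu}, who used a lattice inequality and a virial identity. Stability of the degree-one vortex is due to Mironescu \cite{Mi} without magnetic field and to Gustafson and Sigal \cite{GS} with it.

We borrow several ideas besides the logarithmic sliding of \cite{INSZ1}, which is itself a variant of the sliding method \cite{BN}. From \cite{GS} we take the plan of fixing the background gauge, recognizing the translation mode as a positive ground state, and comparing higher modes with it. We carry this out with Hardy decompositions, as in \cite{INSZ1,INSZ2}. Radial derivatives of the profile are also used to treat a radial Hessian in \cite{Mu}. The space $\cH$ is modelled on the one used by Taubes \cite{Ta} for $V\equiv0$.

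For the monopole, that plan deals with one of the two parity classes. In the other class the couplings do not have the signs needed for a ground state argument. There we use an identity of Bogomolny type with the weight $h^2-(K'/K)^2$, which is positive by the last inequality of Theorem \ref{thm:unique}.

Section \ref{sec:exist} treats existence and the behaviour at the end points, and Section \ref{sec:unique} treats uniqueness and monotonicity. Section \ref{sec:refined} completes the proof of Theorem \ref{thm:unique} and derives the weighted identity. Theorem \ref{thm:linear} is proved in Section \ref{sec:linear}, and Theorem \ref{thm:nonlinear} and Corollary \ref{cor:orbital} in Section \ref{sec:nonlinear}. The appendices contain the computation of the second variation and the Hardy decomposition. Condition \eqref{condV} is assumed throughout.

\section{Existence and behaviour at the end points}\label{sec:exist}

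By a \emph{solution} we mean a $C^2$ solution of \eqref{ODE}--\eqref{BC}. It is smooth in $(0,\infty)$. We call it \emph{non-negative} if $h,K\ge0$. A dot denotes differentiation in $t=\log r$.

\begin{lemma}\label{lem:range}
Every solution satisfies $|h|<1$ and $|K|<1$ in $(0,\infty)$, and the zeros of $h$ and $K$ there are simple. In particular, a non-negative solution satisfies $0<h,K<1$.
\end{lemma}

\begin{proof}
On a component of $\{h>1\}$ we have $(r^2h')'\ge0$, and $h$ tends to $1$ at both ends. This contradicts the maximum principle. The same reasoning applies to $-h$ and to $\pm K$, so $|h|,|K|\le1$. The functions $1\pm h$ and $1\pm K$ are then non-negative super-solutions of linear equations with locally bounded coefficients. They are positive by the strong maximum principle. Finally, each of $h$ and $K$ is a non-trivial solution of a linear homogeneous second order equation, so its zeros are simple.
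\end{proof}

For completeness we recall the variational construction, which goes back to \cite{TFS}.

\begin{proposition}\label{prop:exist}
There is a non-negative solution.
\end{proposition}

\begin{proof}
We minimize \eqref{Irad} over $H^1_{\rm loc}(0,\infty)^2$. The infimum is finite. Replacing $h,K$ by $\min(|h|,1)$, $\min(|K|,1)$ does not increase $I$, so there is a minimizing sequence with values in $[0,1]^2$. It is bounded in $H^1_{\rm loc}$, and lower semicontinuity gives a minimizer with values in $[0,1]^2$. This minimizer solves \eqref{ODE}.

Since $K'$ and $rh'$ are square integrable, the limits $K(0)$ and $h(\infty)$ exist. Both equal $1$ because $I<\infty$. Then $K\in H^1(1,\infty)$, so $K(\infty)=0$. Finally, $\ddot h+\dot h=2K^2h+e^{2t}V'(h)$. If $t_j\to-\infty$, a subsequence of $h(t_j+\cdot)$ converges locally to a bounded solution of $\ddot f+\dot f=2f$ on $\RR$. This solution is zero, so $h(0)=0$.
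\end{proof}

\begin{proposition}\label{prop:ends}
Let $(h,K)$ be a non-negative solution.

{\rm(i)} The functions $h/r$ and $(1-K)/r^2$ extend to smooth even functions on $\RR$.

{\rm(ii)} The functions $K$ and $1-h$, and all their derivatives, decay exponentially as $r\to\infty$.
\end{proposition}

\begin{proof}
(i) As $r\to0$,
\[
-(r^2h')'+(2+o(1))h=0,\qquad -r^2(1-K)''+(2+o(1))(1-K)=r^2h^2K .
\]
Comparison with multiples of $r^{3/4}$ and $r^{7/4}$ shows that $f=h/r$ and $g=(1-K)/r^2$ are $O(r^{-1/4})$. As radial functions on $\RR^5\setminus\{0\}$, they satisfy
\[
\Delta f=\Big(\frac{V'(h)}{h}-2g(1+K)\Big)f,\qquad \Delta g=-3g^2+r^2g^3-f^2K .
\]
The right-hand sides are $O(r^{-1/2})$, so the singularity is removable and $f,g$ are bounded near $0$. Since $V$ is even, the right-hand sides are smooth functions of $(r^2,f,g)$. By elliptic regularity, $f$ and $g$ are smooth on $\RR^5$.

(ii) For large $r$ we have $K''\ge K/4$, so $K\le Ce^{-r/2}$. The function $\xi=1-h$ satisfies
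\[
-\xi''-\frac2r\xi'+(V''(1)+o(1))\xi=\frac{2K^2h}{r^2},
\]
so comparison gives $\xi\le Ce^{-\eps r}$ for small $\eps>0$. The bounds on derivatives follow from the equations by interior estimates.
\end{proof}

\section{Uniqueness and monotonicity of the profile}\label{sec:unique}

\subsection{Non-negative solutions}

\begin{proposition}\label{prop:slide}
Let $(h_1,K_1)$ and $(h_2,K_2)$ be non-negative solutions. Then
\[
h_1(\theta r)\ge h_2(r)\quad\text{and}\quad K_1(\theta r)\le K_2(r)\qquad\text{for all }r>0,\ \theta\ge1 .
\]
\end{proposition}

\begin{proof}
Fix $\theta>1$. Put $\bar h(r)=h_1(\theta r)$, $\bar K(r)=K_1(\theta r)$, $\xi=\bar h-h_2$ and $\omega=K_2-\bar K$. By \eqref{ODE} and Lemma \ref{lem:range},
\begin{equation}\label{diff}
\begin{aligned}
-(r^2\xi')'+c_{11}\xi-c_{12}\omega&=-(\theta^2-1)r^2V'(\bar h)>0,\\
-r^2\omega''+c_{22}\omega-c_{21}\xi&=(\theta^2-1)r^2\bar h^2\bar K>0,
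\end{aligned}
\end{equation}
where
\begin{align*}
c_{11}&=2\bar K^2+r^2\int_0^1V''(h_2+s\xi)\,ds, & c_{12}&=2h_2(K_2+\bar K)>0,\\
c_{22}&=K_2^2+K_2\bar K+\bar K^2-1+r^2h_2^2, & c_{21}&=r^2\bar K(h_2+\bar h)>0 .
\end{align*}

\step{Step 1: There are $0<\delta<1<R$, independent of $\theta$, such that $\xi,\omega\ge0$ on $[\delta/\theta,R]$ implies $\xi,\omega\ge0$ on $(0,\infty)$.}
Uniformly in $\theta>1$, the vector $(c_{11},c_{12},c_{22},c_{21})$ tends to $(2,0,2,0)$ as $\theta r\to0$. Divided by $r^2$, it tends to $(V''(1),0,1,0)$ as $r\to\infty$. Choose $\delta$ and $R$ so that $c_{11}>c_{12}$ and $c_{22}>c_{21}$ outside $[\delta/\theta,R]$.

The function $\min(\xi,\omega)$ tends to $0$ at both ends. If it were negative somewhere, it would attain a negative minimum at some $r_0\notin[\delta/\theta,R]$. Suppose this minimum is $\xi(r_0)$. Then at $r_0$ we have $(r^2\xi')'\ge0$ and
\[
c_{11}\xi-c_{12}\omega\le(c_{11}-c_{12})\xi<0,
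\]
contrary to the first line of \eqref{diff}. If the minimum is $\omega(r_0)$, the second line gives the same contradiction.

\step{Step 2: $\xi,\omega\ge0$ for large $\theta$.}
Choose $\eps\in(0,1)$ so that $h_2<\inf_{[\delta,\infty)}h_1$ and $K_2>\sup_{[\delta,\infty)}K_1$ on $(0,\eps]$. Then $\xi,\omega>0$ on $[\delta/\theta,\eps]$. On $[\eps,R]$ we have $(\bar h,\bar K)\to(1,0)$ uniformly as $\theta\to\infty$, so $\xi,\omega>0$ there for large $\theta$. Step 1 applies.

\step{Step 3: Sliding.}
Let $\theta_*\ge1$ be the least number such that $\xi,\omega\ge0$ for all $\theta>\theta_*$. Suppose $\theta_*>1$. By continuity, $\xi,\omega\ge0$ for $\theta=\theta_*$. At a zero of $\xi$ or $\omega$, the corresponding left-hand side of \eqref{diff} would be non-positive. Hence $\xi,\omega>0$ on the compact interval $[\delta/\theta_*,R]$. This persists for $\theta$ slightly below $\theta_*$, and Step 1 then contradicts the choice of $\theta_*$. So $\theta_*=1$, and the case $\theta=1$ follows by continuity.
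\end{proof}

\begin{corollary}\label{cor:mono}
The non-negative solution is unique, and $h'>0>K'$ in $(0,\infty)$.
\end{corollary}

\begin{proof}
For uniqueness, take $\theta=1$ and exchange the two solutions. Comparing a solution with itself gives $h'\ge0\ge K'$. At a zero of $h'$ we would have $h''=0$ and $h'''\ge0$, whereas \eqref{ODE} gives $h'''=(2K^2/r^2)'h<0$. At a zero of $K'$ we would have $K'''\le0$, whereas \eqref{ODE} gives $K'''=2K(1-K^2)/r^3+2hh'K>0$.
\end{proof}

\subsection{Removing the sign assumption}

\begin{proposition}\label{prop:sign}
Every solution is non-negative.
\end{proposition}

\begin{proof}
\step{Step 1: Two inequalities for $h$.}
Let $\Lambda=\frac12h'^2+h^2/r^2-V(h)$. Since $K^2<1$ and $(h,h')\ne(0,0)$,
\[
\Lambda'=-\frac2r\Big[h'^2-(1+K^2)\,h'\,\frac hr+\frac{h^2}{r^2}\Big]<0 .
\]
Also $\Lambda\ge-V(h)$, and $V(h)\to0$ at infinity. Therefore
\begin{equation}\label{Lyap1}
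V(h)<\frac12h'^2+\frac{h^2}{r^2}\qquad\text{in }(0,\infty).
\end{equation}

Next suppose that $hh'<0$ on an interval $(r_0,r_1)$, and take $r_0$ minimal. Since $h(0)=0$ and $|h|$ decreases on the interval, we have $r_0>0$ and $h(r_0)\neq0$. Hence $h'(r_0)=0$. On $(r_0,r_1)$,
\[
\Big(\frac12h'^2-V(h)\Big)'=-\frac2rh'^2+\frac{2K^2}{r^2}hh'\le0 .
\]
As $V\ge0$, we obtain
\begin{equation}\label{Lyap2}
\frac12h'(r_1)^2\le V(h(r_1))\quad\text{whenever $hh'<0$ immediately to the left of $r_1$.}
\end{equation}
Zeros of $h$ are simple, so \eqref{Lyap2} would hold at any such zero, contradicting \eqref{Lyap1}. Thus $0<h<1$.

\step{Step 2: $(rh)'>0$.}
Suppose that $h'(r_1)\le-h(r_1)/r_1$. Since $h<1=h(\infty)$, there is a first zero $r_2>r_1$ of $h'$. After increasing $r_1$ within $[r_1,r_2)$, we may assume $h'(r_1)=-h(r_1)/r_1$. We have
\[
\Big(h'+\frac{2h}r\Big)'=\frac{2(K^2-1)}{r^2}h+V'(h)<0,
\]
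so $2h(r_2)/r_2<h(r_1)/r_1$. Now \eqref{Lyap2}, the monotonicity of $V$ and \eqref{Lyap1} give
\[
\frac{h(r_1)^2}{2r_1^2}\le V(h(r_1))\le V(h(r_2))<\frac{h(r_2)^2}{r_2^2}<\frac{h(r_1)^2}{4r_1^2},
\]
which is impossible.

\step{Step 3: $K\ge0$.}
Put $m=r^2h^2$ and $N=1-K^2-m$. Then $\dot m>0$ by Step 2, and
\[
\ddot K-\dot K+NK=0 .
\]
If $K$ is negative somewhere, it has a negative minimum at some $t_1$. There $N\ge0$ and $\dot N=-\dot m<0$. So $N>0$ on a maximal interval $(t_0,t_1)$, with $t_0\ge-\infty$. We have $N\to0$ as $t\downarrow t_0$; if $t_0=-\infty$, this follows from \eqref{BC}. On $(t_0,t_1)$ the function $\Gamma=\frac12\dot K^2-\frac14N^2$ satisfies
\[
\dot\Gamma=\dot K^2+\tfrac12N\dot m>0 .
\]
But $\lim_{t\downarrow t_0}\Gamma\ge0\ge\Gamma(t_1)$, a contradiction.
\end{proof}

\section{A refined inequality and a weighted Bogomolny identity}\label{sec:refined}

From here on $(h,K)$ is the unique solution. We use the positive functions
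\[
k=-\frac{K'}K,\qquad b=\frac{1-K^2}{r^2},\qquad \beta=-\frac{K'}r,\qquad z=\frac{Kh}{r}.
\]

\begin{lemma}\label{lem:kh}
We have $k<h$ in $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $v=K'+hK$ and $w=r^2h'-1+K^2$. By \eqref{ODE},
\[
v'=hv+\frac{K}{r^2}w,\qquad w'=2Kv+r^2V'(h).
\]
With $\rho=\exp\int_0^rh$ and $f=v/\rho$, this becomes
\[
\Big(\frac{r^2\rho}{K}f'\Big)'=2K\rho f+r^2V'(h).
\]
By Proposition \ref{prop:ends}, $f$ tends to $0$ at both ends. At a non-positive interior minimum of $f$, the left-hand side would be non-negative and the right-hand side negative. Hence $f>0$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Combine Propositions \ref{prop:exist} and \ref{prop:sign}, Corollary \ref{cor:mono}, and Lemmas \ref{lem:range} and \ref{lem:kh}.
\end{proof}

We now show that $A$ minimizes the energy when the Higgs field is frozen. A vector is called \emph{tangent} if it is orthogonal to $n$. Let $J=n\times$, and let $e_1$, $e_2=Je_1$ be a local orthonormal tangent frame. For tangent $e$, \eqref{monopole} gives $D_nn=0$, $D_en=Ke/r$ and
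\begin{equation}\label{curv}
F(e_1,e_2)=-b\,n,\qquad F(n,e)=-\beta Je,\qquad D_n\Phi=h'n,\qquad D_e\Phi=z\,e .
\end{equation}
Let $\hat A$ be any smooth gauge potential on $\RR^3\setminus\{0\}$, with covariant derivative $\hat D$ and curvature $\hat F$. Put $\hat B_i=\frac12\sum\epsilon_{ijl}\hat F_{jl}$ and $W=\hat Dn$, and define
\[
\cR(\hat A)=\Big(\big(\hat B_i+b\,n_i\,n+kW_i\big)_{i},\ \sqrt{h^2-k^2}\;W(n),\ \sqrt{h^2-k^2}\,\big(W(e_2)-JW(e_1)\big)\Big).
\]
The norm of $\cR(\hat A)$ does not depend on the frame, and $\cR(A)=0$ by \eqref{curv}. Let $\cL$ be the linearization of $\cR$ at $A$.

\begin{proposition}\label{prop:bog}
For every $a=(a_1,a_2,a_3)\in C_c^\infty(\RR^3\setminus\{0\})$,
\[
\cE[(A+a,\Phi)]-\cE[\bA]=\frac12\int_{\RR^3}|\cR(A+a)|^2\,dx .
\]
Consequently $Q[(a,0)]=\int_{\RR^3}|\cL a|^2\,dx$.
\end{proposition}

\begin{proof}
Let $\hat A=A+a$ and $G_i=n\cdot\hat B_i$. The Bianchi identity gives $\dv G=\sum_i\hat B_i\cdot W_i$, and the equation for $K$ gives $b-k'=h^2-k^2$. Expanding the squares, we find
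\[
|\cR(\hat A)|^2=|\hat B|^2+h^2|W|^2+b^2+2\dv(kG)+2(h^2-k^2)\,\Omega(\hat A),
\]
where
\[
\Omega(\hat A)=n\cdot\hat F(e_1,e_2)-n\cdot\big(W(e_1)\times W(e_2)\big)
\]
is the radial component of 't Hooft's abelian magnetic field. Inserting $W=Dn+a\times n$ gives
\[
\Omega(A+a)-\Omega(A)=d(n\cdot a)(e_1,e_2),
\]
and this integrates to zero on every sphere centred at the origin. Now subtract the identity for $a=0$, integrate, and use $|\hat D\Phi|^2=h'^2+h^2|W|^2$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $a$ be smooth on $\RR^3\setminus\{0\}$, with $\cL a=0$ and $a(e_1)\cdot e_2=a(e_2)\cdot e_1$. Then
\[
a=D(\zeta n),\qquad\text{where }\ \zeta=\frac{r}{2K}\big(a(e_1)\cdot e_1+a(e_2)\cdot e_2\big).
\]
\end{lemma}

\begin{proof}
The linearization of $W$ is $a\times n$. For tangent $e$, let $Me$ be the tangent part of $a(e)$. By Lemma \ref{lem:kh}, the last two components of $\cL a=0$ say that $a(n)$ is parallel to $n$ and that $MJ=JM$. Since $M$ is symmetric, it equals $K\zeta/r$ times the identity. Hence $a-D(\zeta n)=\alpha\,n$ for a real one-form $\alpha$.

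Gauge rotations about $n$ preserve the equation $\cR=0$, so $\cL(D(\zeta n))=0$. Thus $\cL(\alpha n)=0$. The first component of this equation reads
\[
d\alpha(e,f)\,n+\alpha(f)D_en-\alpha(e)D_fn=0\qquad\text{for all }e,f\in\RR^3 .
\]
Taking tangent parts for $(e,f)=(e_1,e_2)$ and $(n,e_1)$ gives $\alpha=0$.
\end{proof}

\section{Linear stability and nondegeneracy}\label{sec:linear}

\subsection{Functional setting}

By Proposition \ref{prop:ends} and \eqref{curv}, $\bA$ is smooth on $\RR^3$ and bounded together with all its derivatives. Moreover $F_{\mu\nu}\in H^m(\RR^3)$ for every $m$, and
\begin{equation}\label{decay}
|A|+|\nabla\Phi|\le\frac C{1+r},\qquad|\nabla A|+|F_{\mu\nu}|\le\frac{C}{(1+r)^2}.
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(\RR^3)$. Let $\cZ$ be the completion of $C_c^\infty(\RR^3;\RR^3)$ for the norm $\|\chi\|_\cZ=\|\bD\chi\|_2$, and let $\chi^\perp$ be the tangent part of $\chi$. The inequalities of Kato, Hardy and Sobolev, together with $|D_4\chi|=h|\chi^\perp|$, give
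\begin{equation}\label{embed}
\|\chi/r\|_2+\|\chi\|_6+\|\nabla\chi\|_2+\|\chi^\perp\|_2+\|\chi^\perp\|_3\le C\|\chi\|_\cZ .
\end{equation}
Thus $\cZ=\{\chi\in L^6:\nabla\chi,\ \Phi\times\chi\in L^2\}$ and $\cH=\{u\in\cZ^4:u_4\in L^2\}$. Since a point has zero capacity, $C_c^\infty(\RR^3\setminus\{0\})$ is dense in both spaces. From $|v\times w|\le|v^\perp||w|+|v||w^\perp|$ we get
\begin{equation}\label{product}
\|v\times w\|_2\le C\|v\|_\cZ\|w\|_\cZ .
\end{equation}
The curvature of $\bA+u$ is $F_{\mu\nu}+D_\mu u_\nu-D_\nu u_\mu+u_\mu\times u_\nu$. By \eqref{product} and the growth bound in \eqref{condV}, the map $u\mapsto\cE[\bA+u]$ is therefore $C^2$ on $\cH$. As $\bA$ is a critical point,
\begin{equation}\label{Taylor}
\cE[\bA+u]-\cE[\bA]=\tfrac12Q[u]+o(\|u\|_\cH^2)\qquad\text{as }\|u\|_\cH\to0.
\end{equation}
Gauge and translation invariance give, for the associated bilinear form,
\begin{equation}\label{invariance}
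Q(\bD\chi,w)=Q(T_j,w)=0\qquad(w\in\cH,\ j=1,2,3)
\end{equation}
whenever $\chi\in H^2_{\rm loc}$ and $\bD\chi\in\cH$. Indeed, this is a local statement for $w\in C_c^\infty$, and it extends by density.

Let $\cX=\{\chi\in\cZ:\nabla^2\chi\in L^2\}$ and $\cY=L^2\cap\cZ^*$, with their natural norms. Then $\cX\subset W^{1,6}\subset L^\infty$. By \eqref{decay} and \eqref{embed}, the maps $\bD:\cX\to H^1$ and $\bD^*:H^1\to\cY$ are bounded.

\begin{lemma}\label{lem:gauge}
The operator $\bD^*\bD:\cX\to\cY$ is an isomorphism. The solutions of $(r^2f')'=2K^2f$ that are bounded near $0$ are the multiples of a solution $\gamma$ of \eqref{gamma}, and $\gamma n-\Phi\in\cX$. The fields $T_0,\dots,T_3$ are linearly independent elements of $H^1$, and $\bD^*u=0$, $\widetilde Q[u]=0$ for $u\in\cN$.
\end{lemma}

\begin{proof}
Given $f\in\cY$, the Riesz theorem gives a unique $\chi\in\cZ$ with $\bD^*\bD\chi=f$. By \eqref{decay} and \eqref{embed}, $\Delta\chi\in L^2$, so $\chi\in\cX$.

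The equation in \eqref{gamma} says that $\gamma/r$ is a radial solution of $\Delta f=-2bf$ in $\RR^5$. Up to a factor there is one smooth radial solution, and all other solutions are of order $r^{-3}$ at the origin. Take the smooth one with $f(0)>0$. Then $\gamma$ is positive and increasing, while $\gamma/r$ is decreasing. Since $K$ decays exponentially, $r^2\gamma'$ has a finite limit. We can therefore normalize $\gamma(\infty)=1$. Then $1-\gamma$, $r\gamma'$ and $r^2\gamma''$ are $O(1/r)$, which gives $\gamma n-\Phi\in\cX$ and $T_0\in H^1$.

The identity $\bD^*T_0=0$ is the equation for $\gamma$. For $j\ge1$, the identity $\bD^*T_j=0$ is the Euler--Lagrange equation for $A_j$. So $\widetilde Q$ vanishes on $\cN$ by \eqref{invariance}. Finally, the Higgs component of $\sum_{j=0}^3y_jT_j$ has scalar product $h'\sum_{j=1}^3y_jn_j$ with $n$, and $T_0\ne0$. This proves independence.
\end{proof}

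\subsection{Separation of variables}

Write $u=(a,u_4)$ and, for tangent $e$,
\begin{equation}\label{components}
u_4=\eta\,n+Z,\quad a(n)=p\,n+X,\quad a(e)=(Y\cdot e)\,n+Me,\quad M=\frac{\sigma\,{\rm Id}+\kappa J}{\sqrt2}+S .
\end{equation}
For each $r$, the quantities $\eta,p,\sigma,\kappa$ are functions on $\Sph$, the quantities $X,Y,Z$ are tangent vector fields, and $S$ is a symmetric traceless endomorphism field. In this subsection and in Appendix \ref{app:hess}, $\nabla$ and $\dv$ refer to the unit sphere. We show in Appendix \ref{app:hess} that, for $u\in C_c^\infty(\RR^3\setminus\{0\})$,
\[
\widetilde Q[u]=\int_0^\infty\!\!\int_{\Sph}\big(r^2|\partial_ru|^2+\mathcal W\big)\,d\mu_{\Sph}\,dr,
\]
where
\begin{equation}\label{W}
\begin{aligned}
\mathcal W={}&|\nabla\eta|^2+|\nabla p|^2+|\nabla\sigma|^2+|\nabla\kappa|^2+|\nabla X|^2+|\nabla Y|^2+|\nabla Z|^2+|\nabla S|^2\\
&+(2K^2+r^2V''(h))\eta^2+2(1+K^2)p^2+(3K^2-1+r^2h^2)(\sigma^2+\kappa^2)\\
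&+(2+K^2+r^2h^2)|X|^2+(1+2K^2)|Y|^2\\
&+\big(K^2+r^2h^2+r^2V'(h)/h\big)|Z|^2+(3-K^2+r^2h^2)|S|^2\\
&+4(K-rK')(X\cdot Y-\sqrt2\,p\sigma)+4r^2h'\,JX\cdot Z+4rKh\,(Y\cdot JZ+\sqrt2\,\eta\kappa)\\
&-4K\nabla\eta\cdot Z-4\nabla p\cdot(KX+Y)+2\sqrt2\,J\nabla\kappa\cdot(X-KY)\\
&+(2\sqrt2\,\nabla\sigma+4\dv S)\cdot(X+KY).
\end{aligned}
\end{equation}

Let $\psi$ run through a real orthonormal basis of spherical harmonics, with $-\Delta_{\Sph}\psi=L\psi$ and $L\in\{0,2,6,12,\dots\}$. Put
\[
U=\frac{\nabla\psi}{\sqrt L}\quad(L\ge2),\qquad \Theta=\frac{\nabla^2\psi+\frac L2\psi\,{\rm Id}}{\sqrt{L(L-2)/2}}\quad(L\ge6).
\]
These are the standard vector and tensor harmonics. The fields $U,JU$ form an orthonormal basis of tangent vector fields, and $\Theta,J\Theta$ form one of symmetric traceless endomorphism fields. They are eigenfields of $\nabla^*\nabla$ with eigenvalues $L-1$ and $L-4$ respectively. Also
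\[
\dv\Theta=-\sqrt{(L-2)/2}\;U,\qquad\dv(J\Theta)=J\dv\Theta .
\]
To each $\psi$ we attach two spaces of perturbations, which we call \emph{modes}.
\begin{itemize}
\item In the \emph{even} mode, $p=\sigma=0$ and, for functions $f_1,\dots,f_6$ of $r$,
\[
\eta=f_1\psi,\quad\kappa=-f_2\psi,\quad Z=f_3U,\quad X=f_4JU,\quad Y=-f_5JU,\quad S=f_6J\Theta .
\]
\item In the \emph{odd} mode, $\eta=\kappa=0$, and $p,\sigma,X,Y,Z,S$ are functions of $r$ times $\psi,\psi,U,U,JU,\Theta$ respectively.
\end{itemize}
Components involving $U$ or $\Theta$ are omitted when these are not defined.

By \eqref{W}, distinct modes are orthogonal for $\widetilde Q$. The same computation, without the terms involving $F$ and $V$, shows that they are orthogonal in $\cH$. Their span is dense, and the projections onto them preserve $C_c^\infty(\RR^3\setminus\{0\})$. Hence, for every $u\in\cH$, $\widetilde Q[u]$ is the sum of the values of $\widetilde Q$ on the projections of $u$. Within each mode we may compute with functions in $C_c^\infty(0,\infty)$ and extend lower bounds by density and lower semicontinuity.

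\subsection{Even modes}

\begin{lemma}\label{lem:even}
The form $\widetilde Q$ is non-negative on every even mode. If $u$ lies in an even mode and $\widetilde Q[u]=0$, then $u\in{\rm span}\{T_1,T_2,T_3\}$.
\end{lemma}

\begin{proof}
By \eqref{W}, $\widetilde Q[u]=\int_0^\infty\big(r^2|f'|^2+q_L(f)\big)dr$, where
\begin{align*}
q_L(f)={}&(L+2K^2+r^2V''(h))f_1^2+(L-1+3K^2+r^2h^2)f_2^2\\
&+\big(L-1+K^2+r^2h^2+r^2V'(h)/h\big)f_3^2+(L+1+K^2+r^2h^2)f_4^2\\
&+(L+2K^2)f_5^2+(L-1-K^2+r^2h^2)f_6^2\\
&-4\sqrt2\,rKh\,f_1f_2-4r^2h'f_3f_4-4rKh\,f_3f_5-4(K-rK')f_4f_5\\
&-\sqrt L\,\big[4Kf_1f_3+2\sqrt2\,f_2(f_4+Kf_5)\big]-2\sqrt{2(L-2)}\,f_6(f_4-Kf_5).
\end{align*}
Let $\mathsf M_L$ be the symmetric matrix of $q_L$. It has size $2$ for $L=0$ and size $5$ for $L=2$. In these two cases its off-diagonal entries are non-positive, by Theorem \ref{thm:unique}.

\step{Step 1: $L=0$.}
We use the generator of the dilations of Section \ref{sec:unique}, namely $\bar f=(rh',-\sqrt2K')$. Its components are positive, and differentiating \eqref{ODE} gives
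\[
-(r^2\bar f')'+\mathsf M_0\bar f=\big(-2r^2V'(h),\ 2\sqrt2\,rh^2K\big).
\]
Both components on the right are positive. By Lemma \ref{lem:hardy}, $\widetilde Q[u]>0$ unless $u=0$.

\step{Step 2: $L=2$.}
Here $\psi=y\cdot n$ for some $y\in\RR^3$. By \eqref{curv}, the translation mode $\sum y_jT_j$ belongs to this even mode, with coefficients
\[
\bar f=\big(h',\ \sqrt2\,\beta,\ \sqrt2\,z,\ \sqrt2\,\beta,\ \sqrt2\,b\big).
\]
All five are positive. By \eqref{invariance} and Lemma \ref{lem:gauge}, or by differentiating \eqref{ODE}, we have $-(r^2\bar f')'+\mathsf M_2\bar f=0$. Lemma \ref{lem:hardy} gives
\begin{equation}\label{L2}
\int_0^\infty\Big(r^2\sum_{i=1}^5f_i'^2+q_2(f_1,\dots,f_5)\Big)dr\ge0 .
\end{equation}
In case of equality, each quotient $f_i/\bar f_i$ is constant. The constants agree, because the entries of $\mathsf M_2$ in positions $12$, $13$, $34$ and $35$ are negative. So $f$ is a multiple of $\bar f$.

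\step{Step 3: $L\ge6$.}
We compare $q_L$ with $q_2$. Put $d=L-2$, so that
\[
\sqrt L-\sqrt2=\frac{d}{\sqrt L+\sqrt2}\le\frac d3 .
\]
The three mixed terms of $q_L-q_2$ are then bounded in absolute value by
\begin{align*}
\tfrac{4d}3K|f_1f_3|&\le\tfrac{2d}3(f_1^2+f_3^2),\\
\tfrac{2\sqrt2\,d}{3}|f_2||f_4+Kf_5|&\le\tfrac{2d}3f_2^2+\tfrac d3(f_4+Kf_5)^2,\\
2\sqrt{2d}\,|f_6||f_4-Kf_5|&\le4f_6^2+\tfrac d2(f_4-Kf_5)^2 .
\end{align*}
Using $(f_4+Kf_5)^2+(f_4-Kf_5)^2=2f_4^2+2K^2f_5^2$, we obtain
\[
q_L-q_2\ge\frac d3(f_1^2+f_2^2+f_3^2)+\frac d6(f_4+Kf_5)^2+d(1-K^2)f_5^2+(L-5-K^2)f_6^2 .
\]
The right-hand side is positive definite for each $r>0$. Together with \eqref{L2}, this gives $\widetilde Q[u]>0$ unless $u=0$.
\end{proof}

\subsection{Odd modes}

\begin{lemma}\label{lem:odd}
The form $\widetilde Q$ is non-negative on every odd mode. If $u$ lies in an odd mode and $\widetilde Q[u]=0$, then $u$ is a multiple of $T_0$.
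\end{lemma}

\begin{proof}
\step{Step 1: Non-negativity.}
Since $\eta=0$, the Higgs perturbation can be gauged away. With $\chi=-JZ/h$ we have $\Phi\times\chi=Z$, so $u-\bD\chi=(a-D\chi,0)$. If $u\in C_c^\infty(\RR^3\setminus\{0\})$, then \eqref{invariance} and Proposition \ref{prop:bog} give
\begin{equation}\label{oddsq}
\widetilde Q[u]=\|\cL(a-D\chi)\|_2^2+\|\bD^*u\|_2^2 .
\end{equation}
Convergence in $\cH$ implies convergence of $\cL(a-D\chi)$ as distributions on $\RR^3\setminus\{0\}$. So \eqref{oddsq} holds with ``$\ge$'' on the whole mode.

\step{Step 2: Null vectors are pure gauge.}
By Step 1 and Lemma \ref{lem:even}, $\widetilde Q\ge0$ on $\cH$. Let $u$ lie in an odd mode, with $\widetilde Q[u]=0$. Then $u$ minimizes $\widetilde Q$. By \eqref{Weitz}, it solves a system with smooth coefficients and principal part $-\Delta$, so it is smooth on $\RR^3$.

By Step 1, $\cL(a-D\chi)=0$ and $\bD^*u=0$. On each sphere $\chi$ is a multiple of $\nabla\psi$, so the tangent part of $e\mapsto D_e\chi$ is a multiple of the symmetric tensor $\nabla^2\psi$. Since also $\kappa=0$, Lemma \ref{lem:rigid} applies to $a-D\chi$. Hence, on $\RR^3\setminus\{0\}$,
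\[
u=\bD\xi,\qquad \xi=\xi_1(r)\,\psi\,n+\xi_2(r)\,U,\qquad\bD^*\bD\xi=0 .
\]
Because $|\partial_r\xi|\le|u|$, the field $\xi$ is bounded near the origin. If $L=0$, the equation for $\xi$ reads $(r^2\xi_1')'=2K^2\xi_1$. Then $u$ is a multiple of $T_0$, by Lemma \ref{lem:gauge}.

\step{Step 3: If $L\ge2$, then $u=0$.}
Let $P=\xi_1^2+\xi_2^2$. From $\Delta|\xi|^2=2|u|^2$ we get
\[
(r^2P')'=2r^2\int_{\Sph}|u|^2,\qquad\lim_{r\to0}r^2P'=0 .
\]
Keeping only the components $Y$ and $Z$ of $u$, we have for large $r$
\begin{equation}\label{Plower}
\int_{\Sph}|u|^2\ge\frac{(\sqrt L\,\xi_1-K\xi_2)^2}{r^2}+h^2\xi_2^2\ge\frac{P}{r^2}.
\end{equation}
Suppose $u\ne0$. For large $r$ we then have $P'>0$ and $(r^2P')'\ge2P$. So $P'+2P/r=(r^2P)'/r^2$ is positive and non-decreasing there, and hence $P\ge cr$ for large $r$, with $c>0$. By \eqref{Plower}, $u/r\notin L^2(\RR^3)$. This contradicts \eqref{embed}.
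\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
(i) Lemmas \ref{lem:gauge}, \ref{lem:even} and \ref{lem:odd} show that $\widetilde Q\ge0$, with null space $\cN$. For coercivity, use \eqref{Weitz} to write $\widetilde Q=Q_0+Q_1$, where
\[
Q_0[u]=\sum_{\mu,\nu}\|D_\mu u_\nu\|_2^2+V''(1)\|\Phi\cdot u_4\|_2^2 .
\]
By \eqref{embed}, $Q_0[u]$ is comparable to $\|u\|_\cH^2$. The integrand of $Q_1$ contains no derivatives of $u$. By \eqref{decay}, it is bounded as $r\to\infty$ by
\[
\frac Cr\,\frac{|u|}{r}\,|u^\perp|+o(1)|u_4|^2 .
\]
So $Q_1$ is weakly sequentially continuous on $\cH$, by \eqref{embed} and Rellich's theorem.

If coercivity failed on the given subspace, there would be unit vectors $u^j$ in it with $\widetilde Q[u^j]\to0$ and $u^j\rightharpoonup u$. Then $\widetilde Q[u]=0$ by lower semicontinuity, so $u=0$. Hence $Q_1[u^j]\to0$ and $Q_0[u^j]\to0$, a contradiction.

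(ii) For $u\in H^1$, let $\chi\in\cX$ solve $\bD^*\bD\chi=\bD^*u$. By \eqref{invariance},
\[
Q[u]=Q[u-\bD\chi]=\widetilde Q[u-\bD\chi]\ge0,
\]
with equality only if $u-\bD\chi\in\cN$. Recall that $T_0=\bD(\gamma n)$ is itself an infinitesimal gauge transformation. Non-negativity on $\cH$ follows by density.
\end{proof}

\section{Nonlinear stability}\label{sec:nonlinear}

Choose $\vartheta_0,\dots,\vartheta_3\in C_c^\infty$ such that $\ell(u)=\big(\int u\cdot\vartheta_j\,dx\big)_j$ maps $\cN$ isomorphically onto $\RR^4$. Define the slice
\[
\cS=\{u\in\cH:\ \bD^*u=0,\ \ell(u)=0\}.
\]
By Theorem \ref{thm:linear} and \eqref{Taylor}, there are $c,\eps_1>0$ such that
\begin{equation}\label{slicecoercive}
\cE[\bA+u]-\cE[\bA]\ge c\|u\|_\cH^2\qquad\text{for }u\in\cS,\ \|u\|_\cH\le\eps_1 .
\end{equation}
The next lemma returns a configuration to the slice. It requires no bound on $\|u\|_2$, which the energy does not control.

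\begin{lemma}\label{lem:slice}
There are $\eps_2,C_2>0$ with the following property. If $u\in\cS\cap H^1$, $w\in H^1$ and $\|u\|_\cH+\|w\|_{H^1}\le\eps_2$, then $\bA+u+w$ is equivalent to $\bA+\tilde u$, where
\[
\tilde u\in\cS\cap H^1,\qquad\|\tilde u\|_\cH\le C_2\big(\|u\|_\cH+\|w\|_{H^1}\big).
\]
\end{lemma}

\begin{proof}
\step{Step 1: Covariant translations.}
Regard all fields as functions on $\RR^4$ that do not depend on $x_4$. For $y\in\RR^4$ with $|y|<1$, define $g_y(x)\in SO(3)$ by parallel transport:
\[
\frac{d}{ds}g_{sy}(x)=g_{sy}(x)\circ\Big(\sum_\nu y_\nu A_\nu(x+sy)\times\Big),\qquad g_0={\rm Id}.
\]
All derivatives of $g_y(x)$ in $(x,y)$ are bounded. Let $\tau_y$ be the translation $\bB\mapsto\bB(\cdot+y)$ followed by the gauge transformation $g_y$. On differences of configurations it acts by $\tau_yv=g_y\,v(\cdot+y)$. Differentiating $\tau_{sy}\bA$ in $s$ shows that $\tau_y\bA=\bA+\alpha^y$, with
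\[
\alpha^y_\mu(x)=\int_0^1g_{sy}(x)\sum_\nu y_\nu F_{\nu\mu}(x+sy)\,ds .
\]
Thus $y\mapsto\alpha^y$ is smooth into $H^1$. Its differential at $0$ is $y\mapsto\sum_{j=1}^3y_jT_j-y_4\bD\Phi$.

\step{Step 2: The equation.}
For $\chi\in\cX$, let $e^\chi$ be the gauge transformation $\exp(\chi\times)$. It sends $\bA+u+w$ to $\tau_y\bA+u+v$, where
\[
v=(e^\chi-1)u+e^\chi w-\int_0^1e^{s\chi}\,\bD\chi\,ds-\alpha^y .
\]
The product $(\chi,u)\mapsto\chi\times u$ is bounded from $\cX\times\cH$ to $H^1$. This follows from \eqref{product} and
\[
\|\nabla(\chi\times u)\|_2\le\|\nabla\chi\|_3\|u\|_6+\|\chi\|_\infty\|\nabla u\|_2 .
\]
Expanding the exponentials, we see that $v$ is a smooth $H^1$-valued function of $(\chi,y,u,w)$ near the origin of $\cX\times\RR^4\times\cH\times H^1$. Define
\[
\Psi(\chi,y,u,w)=\Big(\bD^*v-\sum_\mu\alpha^y_\mu\times(u+v)_\mu,\ \Big(\int(u+v)\cdot\tau_y\vartheta_j\,dx\Big)_{j}\Big)\in\cY\times\RR^4 .
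\]
The cross product is bounded from $H^1\times\cZ$ to $\cY$, by \eqref{product} and the identity $(\alpha\times u)\cdot\chi=\alpha\cdot(u\times\chi)$. Hence $\Psi$ is smooth, and $\Psi(0)=0$. If $\bD^*u=0$, then by covariance $\Psi=0$ says exactly that $\tilde u=\tau_y^{-1}(u+v)$ belongs to $\cS$.

\step{Step 3: Solving the equation.}
The differential of $\Psi$ in $(\chi,y)$ at the origin is $(\chi,y)\mapsto-(\bD^*\dot v,\ell(\dot v))$, where
\[
\dot v=\bD\tilde\chi+\sum_{j=1}^3y_jT_j-y_4T_0,\qquad\tilde\chi=\chi+y_4(\gamma n-\Phi)\in\cX .
\]
Since $\bD^*\dot v=\bD^*\bD\tilde\chi$, this map is triangular in $(\tilde\chi,y)$. It is an isomorphism by Lemma \ref{lem:gauge} and the choice of $\ell$. The implicit function theorem, with parameters $(u,w)\in\cH\times H^1$, gives a zero of $\Psi$ with
\[
\|\chi\|_\cX+|y|+\|v\|_{H^1}\le C\big(\|u\|_\cH+\|w\|_{H^1}\big).
\]
If $u\in H^1$, then $\tilde u\in H^1$. Finally, $\|\tilde u\|_\cH$ is the norm of $u+v$ computed with $D_\mu+\alpha_\mu^y\times$ in place of $D_\mu$. By \eqref{product}, it is at most $C\|u+v\|_\cH$.
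\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlinear}]
For $\bB\in\bA+H^1$ put
\[
|w|_\bB=\|w\|_2+\sum_{i=1}^3\|\partial_iw+\bB_i\times w\|_2 .
\]
This is unchanged when the same translation and gauge transformation act on $\bB$ and $w$. We have $\|(\bB_i-A_i)\times w\|_2\le\|\bB-\bA\|_6\|w\|_3$, and Kato's inequality gives $\|w\|_3\le C|w|_\bB$. So $|\cdot|_\bB$ is equivalent to the $H^1$ norm, with constants that depend only on a bound for $\|\bB-\bA\|_6$.

In particular, there is $C_3$ such that $\|w\|_{H^1}\le C_3|w|_{\bA+u}$ whenever $\|u\|_\cH\le1$. Choose $\eps\in(0,1)$ with $(1+C_3)\eps\le\eps_2$ and $C_2(1+C_3)\eps\le\eps_1$, and set $\delta=c\eps^2$.

Along the given path, pick points $\bB^0=\bA,\bB^1,\dots,\bB^m=\bB$ with $|\bB^{j+1}-\bB^j|_{\bB^j}\le\eps$. We claim that each $\bB^j$ is equivalent to $\bA+u^j$, where $u^j\in\cS\cap H^1$ and
\begin{equation}\label{induction}
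c\|u^j\|_\cH^2\le\cE[\bB^j]-\cE[\bA]\le c\eps^2 .
\end{equation}
For $j=0$ take $u^0=0$. Suppose the claim holds for $j$. The transformation that sends $\bB^j$ to $\bA+u^j$ sends $\bB^{j+1}$ to $\bA+u^j+w$, with $\|w\|_{H^1}\le C_3\eps$. Lemma \ref{lem:slice} provides $u^{j+1}\in\cS\cap H^1$ with $\|u^{j+1}\|_\cH\le\eps_1$. Then \eqref{slicecoercive} gives \eqref{induction} for $j+1$. The case $j=m$ is the first assertion.

For the second assertion, use the path $\bA+sv$, $0\le s\le1$, together with \eqref{Taylor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbital}]
Join $\bA$ to $\bB(0)$ by a segment, and then follow the solution up to time $t$. By \eqref{Taylor} and conservation of energy, $\cE\le\cE[\bA]+C\eps^2$ along this path. For small $\eps$, Theorem \ref{thm:nonlinear} gives
\[
c\|u(t)\|_\cH^2+\tfrac12\|\partial_t\bB(t)\|_2^2\le\cE[\bB(t)]-\cE[\bA]+\tfrac12\|\partial_t\bB(t)\|_2^2\le C\eps^2.\qedhere
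\]
\end{proof}

\appendix

\section{The second variation in spherical components}\label{app:hess}

We derive \eqref{W}. Expanding the energy, we have
\[
Q[u]=\int_{\RR^3}\Big[\sum_{\mu<\nu}\big(|D_\mu u_\nu-D_\nu u_\mu|^2+2F_{\mu\nu}\cdot(u_\mu\times u_\nu)\big)+V''(h)\eta^2+\frac{V'(h)}h|Z|^2\Big]dx .
\]
Integrating by parts and using $[D_\mu,D_\nu]=F_{\mu\nu}\times$, we obtain
\begin{equation}\label{Weitz}
\widetilde Q[u]=\int_{\RR^3}\Big[\sum_{\mu,\nu}|D_\mu u_\nu|^2+4\sum_{\mu<\nu}F_{\mu\nu}\cdot(u_\mu\times u_\nu)+V''(h)\eta^2+\frac{V'(h)}h|Z|^2\Big]dx .
\end{equation}
The last two terms form the Hessian of the smooth function $V(|\cdot|)$ at $\Phi$.

\step{Radial and mass terms.}
Since $A(n)=0$, we have $D_n=\partial_r$. Moreover
\[
|D_4u|^2=h^2(|X|^2+|Z|^2+|M|^2).
\]

\step{Curvature terms.}
By \eqref{curv} and \eqref{components},
\[
\sum_{\mu<\nu}F_{\mu\nu}\cdot(u_\mu\times u_\nu)=-b\det M+\beta\,(X\cdot Y-p\tr M)+h'JX\cdot Z+z\,\big(Y\cdot JZ-\eta\tr(JM)\big).
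\]

\step{Angular terms.}
For tangent $e$ and $f$,
\begin{align*}
rD_eu_4&=(\nabla_e\eta-KZ\cdot e)\,n+\nabla_eZ+K\eta\,e,\\
r(D_ea)(n)&=(\nabla_ep-KX\cdot e-Y\cdot e)\,n+\nabla_eX+Kp\,e-Me,\\
r(D_ea)(f)&=(\nabla_eY\cdot f-K\,Mf\cdot e+p\,e\cdot f)\,n+(\nabla_eM)f+K(Y\cdot f)\,e+(e\cdot f)X .
\end{align*}
We sum the squares over $e,f\in\{e_1,e_2\}$ and integrate by parts on $\Sph$. With $\dv M=\sum_e(\nabla_eM)e$, the resulting integrand is
\begin{align*}
&|\nabla\eta|^2+|\nabla Z|^2+2K^2\eta^2+K^2|Z|^2-4K\nabla\eta\cdot Z\\
&+|\nabla p|^2+|\nabla X|^2+|\nabla Y|^2+|\nabla M|^2-4\nabla p\cdot(KX+Y)+4X\cdot\dv M+4KY\cdot\dv M^{T}\\
&+(1+K^2)(2p^2+|M|^2)+(2+K^2)|X|^2+(1+2K^2)|Y|^2+4K(X\cdot Y-p\tr M).
\end{align*}

Formula \eqref{W} follows by adding $r^2$ times the mass, curvature and potential terms of \eqref{Weitz}, and substituting
\begin{gather*}
|M|^2=\sigma^2+\kappa^2+|S|^2,\qquad2\det M=\sigma^2+\kappa^2-|S|^2,\\
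\tr M=\sqrt2\,\sigma,\qquad\tr(JM)=-\sqrt2\,\kappa,\\
\dv M=\frac{\nabla\sigma+J\nabla\kappa}{\sqrt2}+\dv S,\qquad\dv M^T=\frac{\nabla\sigma-J\nabla\kappa}{\sqrt2}+\dv S .
\end{gather*}

\section{A Hardy decomposition for cooperative systems}

The following ground state identity is standard.

\begin{lemma}\label{lem:hardy}
Let $\mathsf M=(m_{ij})$ be a continuous symmetric matrix function on $(0,\infty)$ with $m_{ij}\le0$ for $i\ne j$. Let $\bar f\in C^2(0,\infty)$ have positive components, and put $\varrho=-(r^2\bar f')'+\mathsf M\bar f$. For $f\in C_c^\infty(0,\infty)$ and $g_i=f_i/\bar f_i$,
\[
\int_0^\infty\big(r^2|f'|^2+f\cdot\mathsf Mf\big)dr=\int_0^\infty\Big[\sum_i\big(r^2\bar f_i^2g_i'^2+\varrho_i\bar f_ig_i^2\big)+\sum_{i<j}|m_{ij}|\bar f_i\bar f_j(g_i-g_j)^2\Big]dr .
\]
\end{lemma}

\begin{proof}
An integration by parts gives
\[
\int_0^\infty r^2f_i'^2\,dr=\int_0^\infty\big(r^2\bar f_i^2g_i'^2-(r^2\bar f_i')'\bar f_ig_i^2\big)dr .
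\]
Insert $-(r^2\bar f_i')'=\varrho_i-\sum_jm_{ij}\bar f_j$, sum over $i$, and use
\[
\sum_{i,j}m_{ij}\bar f_i\bar f_j(g_ig_j-g_i^2)=-\sum_{i<j}m_{ij}\bar f_i\bar f_j(g_i-g_j)^2 .\qedhere
\]
\end{proof}

\end{document}
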